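# Positivity in equivariant hyperbolic Schubert calculus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the structure constants of the Kazhdan–Lusztig Schubert basis of equivariant hyperbolic cohomology alternate in sign, for every flag variety $G/P$. The positivity theorems of Graham, Brion and Anderson–Griffeth–Miller for Schubert structure constants are specializations. For permutations with separated descents, and hence for all products on Grassmannians, we give an explicit positive multiplication rule. We also prove the localization positivity conjecture of Lenart, Zainoulline and Zhong in all types.

## 1. Introduction

### 1.1. Setting

Let $G\supset B\supset T$ be a complex semisimple group, a Borel subgroup and a maximal torus. The quantities below depend only on the root system, so we take $G$ adjoint. Let $W$ be the Weyl group, $w_0$ its longest element, and $\alpha_1,\dots,\alpha_r$ the simple roots. Put $X=G/B$ and $N=\dim X$.

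Let $p,q$ be variables, $a=p+q$ and $u=pq$. The hyperbolic formal group law is
$$F(x,y)=\frac{x+y-axy}{1-uxy}.$$
Its formal group algebra $S$ has elements $x_\lambda$, for $\lambda$ in the root lattice, with $x_{\lambda+\nu}=F(x_\lambda,x_\nu)$. We set
$$z_\lambda=-x_\lambda,\qquad z_i=z_{\alpha_i},\qquad\text{so that}\quad S=\mathbb Z[a,u][[z_1,\dots,z_r]].$$
For every positive root $\beta$ we have $z_\beta\in\mathbb N[a,u][[z_1,\dots,z_r]]$.

Everything is homogeneous for $\deg x_\lambda=1$ and $\deg p=\deg q=-1$. Hence nothing is lost by setting $p=1$, or $(p,q)=(t,t^{-1})$, or $(p,q)=(t,t^{-1})/(t+t^{-1})$. The last normalization, in which $a=1$, is that of [LZZ].

The Hecke algebra $\mathcal H$ has standard basis $H_w$, with $(H_{s_i}+p)(H_{s_i}-q)=0$. Its Kazhdan–Lusztig basis is
$$b_w=\sum_{y\le w}p^{\ell(w)-\ell(y)}P_{y,w}(q/p)\,H_y,\qquad \deg b_w=-\ell(w).$$
Write $b_i=b_{s_i}$. By [KL1, KL2],
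$$b_ib_w=\begin{cases}a\,b_w,&s_iw<w,\\[2pt] b_{s_iw}+\displaystyle\sum_{y<w,\ s_iy<y}\mu(y,w)\,u^{(\ell(w)-\ell(y)+1)/2}\,b_y,&s_iw>w.\end{cases}\tag{1}$$
Here $\mu(y,w)=\mu(w_0w,w_0y)$ is a nonnegative integer, which vanishes unless $\ell(w)-\ell(y)$ is odd.

Restriction to fixed points embeds the hyperbolic cohomology ring $\mathfrak h_T(X)$ in the ring of functions $W\to S$. The right Hecke action of [LZZ] is
$$(b_i\odot f)(w)=\frac{f(w)}{x_{-\alpha_i}}+\frac{s_i(f(s_iw))}{x_{\alpha_i}}.$$
By [LZZ, §3.3], the Bott–Samelson classes are $b_{i_1}\cdots b_{i_l}\odot\mathrm{pt}$, where $\mathrm{pt}$ is the class of the identity point. The *KL-Schubert classes* are $\mathrm{KL}_v=b_v\odot\mathrm{pt}$. We use the signed opposite classes
$$\xi^v(w)=(-1)^{\ell(v)}\,w_0\big(\mathrm{KL}_{w_0v}(w_0w)\big).$$
They form an $S$-basis of $\mathfrak h_T(X)$, so we can write
$$\xi^v\xi^{v'}=\sum_w c_{v,v'}^w\,\xi^w,\qquad c_{v,v'}^w\in S.$$

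For a minimal coset representative $v\in W^J$, the parabolic KL-Schubert class is $\mathrm{KL}_{vw_J}$ [LZZ, §5.3]. Thus the $\xi^v$ with $v\in W^J$ form the corresponding basis of the subring $\mathfrak h_T(G/P_J)$. All results for $G/B$ therefore include the parabolic case.

### 1.2. Previous results

The classes were introduced in [LZ] and [LZZ], together with a smoothness conjecture and a positivity conjecture for their localizations. Lenart, Su, Zainoulline and Zhong [LSZZ] proved the smoothness conjecture. On Grassmannians they also identified the classes with those of Zelevinsky's small resolutions. Lenart, Zehr and Zhong [LZeZ] established Poincaré duality for the classes, and a Billey-type localization formula for type $A$ Grassmannians.

Sign theorems for $c^w_{v,v'}$ are known when $u=0$. They are due to Graham [G] in equivariant cohomology, Brion [Br] in $K$-theory, and Anderson, Griffeth and Miller [AGM] in equivariant $K$-theory.

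For classes of Schubert *cells*, there is the nonequivariant sign theorem of Schürmann, Simpson and Wang for Segre–MacPherson classes [SSW]. There are also the puzzle rules of Knutson and Zinn-Justin for motivic Segre classes [KZ]. Passing from cells to the Kazhdan–Lusztig basis introduces cancellation. I know of no earlier sign theorem or positive rule for $c^w_{v,v'}$ with $u\ne0$.

### 1.3. Results

**Theorem A.** *For every $G$ and all $v,v',w\in W$,*
$$c_{v,v'}^w\in\mathbb N[p,q][[z_1,\dots,z_r]].$$

At $(p,q)=(1,0)$, the class $(-1)^{\ell(v)}\xi^v$ is that of the structure sheaf of the opposite Schubert variety, and $z_i=e^{-\alpha_i}-1$. This recovers the sign theorems of [AGM] and [Br] for these structure constants. At $p=q=0$ we recover [G].

For the multiplication rule, let $W=S_n$, put $z_{ij}=z_{\epsilon_i-\epsilon_j}$, and fix $1\le m<n$. We use the alphabet
$$1<\dots<m<o<m+1<\dots<n,$$
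which has one extra letter $o$. Let $s_i$ act on words by exchanging positions $i$ and $i+1$. We identify a word with the shortest permutation that produces it from its weakly increasing rearrangement. Thus $w\in S_n$ is the word $w^{-1}(1)\cdots w^{-1}(n)$, and $\ell$ counts inversions.

Suppose $v,v'\in S_n$ have *separated descents*:
$$v(1)<\dots<v(m),\qquad v'(m+1)<\dots<v'(n).$$
This holds for any two Grassmannian permutations with descent at $m$. We define:

* $v|v'\in S_{2n}$ is the word of $v$ with $1,\dots,m$ replaced by $o$, followed by the word of $v'$ with $m+1,\dots,n$ replaced by $o$.
* $\hat w\in S_{2n}$ is the word of $w$ with each $i\le m$ replaced by $o\,i$ and each $i>m$ replaced by $i\,o$.
* $d(w)=\#\{(i,j): i\le m<j,\ w(i)>w(j)\}$.

In the Hecke algebra of $S_{2n}$, with coefficients in $S$, put
$$\Sigma=\prod_{i=1,2,\dots,n-1}\ \ \prod_{j=n,n-1,\dots,i+1}\big(b_{i+j-1}+u\,z_{ij}\big),$$
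with factors written from left to right in the indicated order.

**Theorem B.** *If $v,v'$ have separated descents, then $u^{d(w)}c^w_{v,v'}$ is the coefficient of $b_{v|v'}$ in $\Sigma\, b_{\hat w}$. Consequently $c^w_{v,v'}$ is a finite $\mathbb N[a,u]$-linear combination of squarefree monomials in the $z_{ij}$, $i<j$.*

By (1), this rule involves no subtraction. The cone $\mathbb N[a,u]$ is strictly smaller than the cone of symmetric elements of $\mathbb N[p,q]$. I do not know whether Theorem A holds with $\mathbb N[a,u]$ for all products.

**Theorem C.** *Let $G$ be arbitrary, let $w=s_{i_1}\cdots s_{i_l}$ be reduced, and put $\beta_j=s_{i_1}\cdots s_{i_{j-1}}\alpha_{i_j}$. Then*
$$\sum_v\xi^v(w)\,b_v=(1+z_{\beta_1}b_{i_1})\cdots(1+z_{\beta_l}b_{i_l}).$$
*The positivity conjectures [LZ, Conjecture 3.9] and [LZZ, §5.5] hold for every $G/P$, with finite sums of squarefree monomials.*

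Theorems A and B are the main results. The identity in Theorem C is closely related to the duality in [LZeZ] and can also be derived from it. We give a short direct proof. As an example, in type $A_2$ it gives
$$\xi^{s_1}\xi^{s_2}=\xi^{s_1s_2}+\xi^{s_2s_1}+(a+u\,z_{\alpha_1+\alpha_2})\,\xi^{w_0}.$$

## 2. Proof of Theorem C

Define
$$(D_if)(w)=\frac{s_i(f(s_iw))-f(w)}{z_{-\alpha_i}},$$
and let $s_{i^*}=w_0s_iw_0$. Since $1/x_\alpha+1/x_{-\alpha}=a$, the involution $f\mapsto w_0(f(w_0\,\cdot\,))$ conjugates $b_{i^*}\odot$ to $a-D_i$. Applying (1) to $b_{i^*}b_{w_0v}$ therefore gives $D_i\xi^v=0$ if $s_iv>v$. If $s_iv<v$, it gives
$$D_i\xi^v=a\,\xi^v+\xi^{s_iv}+\sum_{y>v,\ s_iy>y}\mu(v,y)\,u^{(\ell(y)-\ell(v)+1)/2}\,\xi^y.$$
The signs are positive because the length differences are odd.

Put $R(w)=\sum_v\xi^v(w)b_v$. In such expressions the coefficients are central, and $W$ acts only on the coefficients. By (1), the formulas above say that $(D_i\xi^v)(w)$ is the coefficient of $b_v$ in $b_iR(w)$. So $D_iR=b_iR$, which is equivalent to
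$$R(s_iw)=(1+z_{\alpha_i}b_i)\,s_i(R(w))\qquad\text{for all } i \text{ and } w.\tag{2}$$
We have $R(e)=1$, since $\mathrm{KL}_{w_0}=1$ and the other $\mathrm{KL}_y$ vanish at $w_0$. Iterating (2) proves the identity, even for nonreduced words.

Now consider a KL-Schubert class of codimension $\kappa$. The conjectures assert that, at $a=1$, each of its localizations is a sum of terms
$$(-1)^{k-\kappa}\,c\,u^{(m-k)/2}\,x_{\gamma_1}\cdots x_{\gamma_m}.$$
Here the $\gamma_j$ are negative roots, $c$ is a positive integer, $\kappa\le k\le m$, and $m-k$ is even. A monomial may occur in several terms.

Let $\kappa=N-\ell(v)$. Then $\mathrm{KL}_v(w_0w)=(-1)^\kappa w_0(\xi^{w_0v}(w))$. Expand the product for $R(w)$. By (1), the coefficient of $b_{w_0v}$ in a product of $m$ generators is a sum of terms $c\,a^ju^h$ with $c\in\mathbb N$ and $m=\kappa+j+2h$. Each such term contributes $(-1)^{m-\kappa}c\,u^h$ times a product of $m$ distinct elements $x_{w_0\beta}$ with $\beta>0$. This has the required form, with $k=m-2h$. Parabolic classes are among the $\mathrm{KL}_v$ and have the same codimension in $G/P$ as in $G/B$. ∎

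## 3. Proof of Theorem A

We show that each coefficient of $c^w_{v,v'}$ is the Hodge polynomial of a single cohomology group. The main point is that the basis dual to $\{\xi^v\}$ is represented by tilting sheaves, for which Artin vanishing applies in both directions. In this section $p=1$.

### 3.1. A vanishing lemma

All sheaf functors are derived, and all stratifications are algebraic Whitney stratifications. For complexes on a smooth variety $Y$, put
$$\mathcal F\star\mathcal G=\mathcal F\otimes\mathcal G[-\dim Y].$$

We use two standard facts on noncharacteristic pullback [KS, §§5.4, 10.3].

* If a map $f:Y'\to Y$ of smooth varieties is transverse to the strata of a perverse sheaf $\mathcal F$, then $f^*\mathcal F[\dim Y'-\dim Y]$ is perverse.
* If $\mathcal F$ and $\mathcal G$ are perverse and constructible for mutually transverse stratifications, then $\mathcal F\star\mathcal G$ is perverse, with Verdier dual $\mathbb D\mathcal F\star\mathbb D\mathcal G$.

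Let $\pi:Y\to V$ be projective and let $\mathcal S$ be a stratification of $Y$. Call an $\mathcal S$-constructible perverse sheaf *elementary* if it is an extension by zero from a locally closed subvariety that is affine over $V$. Call $\mathcal F$ *good* for $(\pi,\mathcal S)$ if both $\mathcal F$ and $\mathbb D\mathcal F$ are iterated extensions of elementary sheaves.

**Lemma 1.** *Let $\mathcal F$ be good for $(\pi,\mathcal S)$.*

1. *The complex $\pi_*\mathcal F$ is perverse.*
2. *If $\mathcal G$ is perverse and constructible for a stratification $\mathcal S'$ transverse to $\mathcal S$, then $\mathcal F\star\mathcal G$ is good for $(\pi,\mathcal S\cap\mathcal S')$.*

*Proof.* If $j_!\mathcal P$ is elementary, then $\mathcal P$ is perverse. By Artin's theorem [BBD, 4.1.2], $\pi_*j_!\mathcal P=(\pi j)_!\mathcal P$ lies in ${}^pD^{\ge0}$. Thus $\pi_*\mathcal F$ and its dual $\pi_*\mathbb D\mathcal F$ both lie in ${}^pD^{\ge0}$, which proves the first claim.

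The functors $\star\,\mathcal G$ and $\star\,\mathbb D\mathcal G$ are exact on $\mathcal S$-constructible perverse sheaves, and they preserve extensions by zero. Together with the formula for the dual, this proves the second claim. ∎

The first part is the argument for proper images of tilting sheaves given in [Y, §2.4], where it is attributed to Bezrukavnikov.

### 3.2. Matching Hodge modules with cohomology classes

For a smooth $T$-variety $Y$, put $h_T(Y)=\prod_kH_T^{2k}(Y;\mathbb Q(q))$. Let
$$x(s)=\frac{1-e^{-s}}{1-qe^{-s}},$$
and let $\operatorname{td}$ be the multiplicative characteristic class associated with $s/x(s)$. For a projective equivariant map $f:Z\to Y$ of smooth varieties, put
$$f_\sharp\theta=f_*(\theta\operatorname{td}Z)/\operatorname{td}Y,\qquad [Z]=f_\sharp1.$$
We write $\int$ for $f_\sharp$ when $Y$ is a point.

These maps satisfy the projection formula and transverse base change. The Euler class of a line bundle $L$ is $x(c_1L)$, and $x(s+s')=F(x(s),x(s'))$. Sending $x_\lambda$ to the Euler class of the character $\lambda$ identifies $h_T(\mathrm{pt})$ with $\mathbb Q(q)[[z_1,\dots,z_r]]$.

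Let $K(Y)$ be the Grothendieck ring of nonequivariant mixed Hodge modules on $Y$ [Sa]. For $f$ as above, put $\langle Z\rangle=[f_*\mathbb Q_Z]\in K(Y)$. The Hodge polynomial
$$\chi_q(E)=\sum_i\dim(\operatorname{gr}_F^iE)\,q^i$$
defines a ring homomorphism $K(\mathrm{pt})\to\mathbb Z[q^{\pm1}]$. For smooth projective $Z$, Hirzebruch–Riemann–Roch gives
$$\int_Z1=\sum_i(-q)^i\chi(Z,\Omega^i_Z)=\chi_q\big([R\Gamma(Z,\mathbb Q)]\big).\tag{3}$$
This also holds equivariantly, because $T$ acts trivially on $H^j(Z,\Omega^i_Z)$.

Say that $\kappa\in K(Y)$ *matches* $\theta\in h_T(Y)$, and write $\kappa\sim\theta$, if
$$\kappa=\sum_k\kappa_k\langle Z_k\rangle,\qquad\theta=\sum_k\chi_q(\kappa_k)\,[Z_k]$$
for finitely many $\kappa_k\in K(\mathrm{pt})$ and projective equivariant maps $Z_k\to Y$ with $Z_k$ smooth. We use the same notion for the trivial torus. By base change and the projection formula, matching is preserved by:

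* projective pushforward;
* pullback along a map transverse to all the $Z_k\to Y$;
* products, provided the two families of maps are pairwise transverse.

On a point, $\kappa\sim\theta$ implies $\theta=\chi_q(\kappa)$, by (3).

**Proposition 2.** *Let $V$ be a $T$-module with weights in $\sum_i\mathbb N\alpha_i$, and let $\mathcal K$ be a mixed Hodge module on $V$. Suppose that $(-1)^{\dim V}[\mathcal K]\sim\theta$, where $\theta\in h_T(V)=h_T(\mathrm{pt})$. Then $\theta\in\mathbb N[q^{\pm1}][[z_1,\dots,z_r]]$.*

*Proof.* We use finite-dimensional mixing spaces, as in [AGM], followed by the two-hyperplane argument of Beilinson [Be1]. Fix $d_1,\dots,d_r\ge0$, and put $d=\sum d_i$ and $\mathbb P=\prod\mathbb P^{d_i}$.

*Step 1: transfer to $\mathbb P$.* Take the principal $T$-bundle on $\mathbb P$ for which $\alpha_i$ induces $\mathcal O(1)$ on the $i$th factor. Denote associated bundles by a subscript $\mathbb P$. Let $\theta_{\mathbb P}$ be the image of $\theta$ in
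$$h(\mathbb P)=\mathbb Q(q)[x_1,\dots,x_r]/(x_i^{d_i+1}),\qquad x_i=x_{\alpha_i}.$$
If $\kappa_k$ and $Z_k$ give the assumed matching, then $\kappa=\sum\kappa_k\langle (Z_k)_{\mathbb P}\rangle\in K(V_{\mathbb P})$ matches the pullback of $\theta_{\mathbb P}$.

Cover $\mathbb P$ by finitely many open sets $O$ that trivialize the principal bundle. On $O\times V$, the class $\kappa$ is the pullback of $(-1)^{\dim V}[\mathcal K]$.

By the assumption on weights, the vector bundle $V_{\mathbb P}$ is globally generated. By generic smoothness, a general section $\gamma$ is transverse to each $(Z_k)_{\mathbb P}\to V_{\mathbb P}$, and each induced map $\gamma_O:O\to V$ is transverse to the strata of $\mathcal K$. Hence $\gamma^*\kappa\sim\theta_{\mathbb P}$. Moreover, $(-1)^d\gamma^*\kappa$ restricts on $O$ to the class of the mixed Hodge module $\gamma_O^*\mathcal K[d-\dim V]$.

The group $K(\mathbb P)$ is free on the simple objects. The multiplicity of a simple object can be read off on any open set meeting its support. So all multiplicities in $(-1)^d\gamma^*\kappa$ are nonnegative. There is therefore a mixed Hodge module $\mathcal K'$ on $\mathbb P$ with
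$$[\mathcal K']\sim(-1)^d\theta_{\mathbb P}.$$

*Step 2: extract a coefficient.* Let $L_i,L_i'\subset\mathbb P$ be the pullbacks of two general hyperplanes in the $i$th factor; they are empty if $d_i=0$. Let $j$ and $j'$ be the inclusions of the affine spaces $\mathbb P\setminus\bigcup L_i$ and $\mathbb P\setminus\bigcup L'_i$. Put
$$\mathcal L=j_!\mathbb Q[d]\star j'_*\mathbb Q[d].$$
This perverse sheaf is extended by zero from the first affine space, and its dual is extended by zero from the second. So it is good for $\mathbb P\to\mathrm{pt}$ and the normal crossing stratification. Also,
$$(-1)^d[\mathcal L]=\prod_i\big(1-\langle L_i\rangle\big)\big(1-[\mathbb Q(-1)]\langle L_i'\rangle\big)\ \sim\ \prod_i(1-x_i)(1-qx_i).$$

By Bertini's theorem, all intersections of these hyperplanes are transverse to the strata of $\mathcal K'$ and to the varieties in its matching. By Lemma 1, the cohomology of $\mathcal L\star\mathcal K'$ is concentrated in degree $0$. Thus
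$$\chi_q\big(H^0(\mathbb P,\mathcal L\star\mathcal K')\big)=(-1)^d\int_{\mathbb P}\theta_{\mathbb P}\prod_i(1-x_i)(1-qx_i).$$

For $k\le n$ we have $\int_{\mathbb P^n}x^k=1+q+\dots+q^{n-k}$. It follows that $\int_{\mathbb P^n}x^k(1-x)(1-qx)=\delta_{k,n}$. So the right side above is the coefficient of $z_1^{d_1}\cdots z_r^{d_r}$ in $\theta$. The left side lies in $\mathbb N[q^{\pm1}]$. ∎

### 3.3. Intersection cohomology and tilting sheaves

Let $C_y=ByB/B$ and $C^y=B^-yB/B$. Let $\mathrm{IC}_y$ and $\mathrm{IC}^y$ be the intersection cohomology Hodge modules of their closures. Choose a reduced word for each $y$. Let $Z_y\to X$ be its Bott–Samelson variety, and let $\tilde b_y$ be the corresponding product of generators $b_i$. The $\tilde b_y$ form a $\mathbb Z[q]$-basis of $\mathcal H$.

Consider the linear map $\mathcal H\to K(X)$ that sends $q$ to $[\mathbb Q(-1)]$ and $H_y$ to the class of $\mathbb Q_{C_y}$ extended by zero. By [KL2, T], it sends $\tilde b_y$ to $\langle Z_y\rangle$ and $b_y$ to $(-1)^{\ell(y)}[\mathrm{IC}_y]$. Fixed point localization gives the Bott–Samelson formula $[Z_y]=\tilde b_y\odot\mathrm{pt}$ in $h_T(X)$. Therefore $(-1)^{\ell(y)}[\mathrm{IC}_y]\sim\mathrm{KL}_y$. Translating by $w_0$ gives
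$$(-1)^N[\mathrm{IC}^v]\sim\xi^v.\tag{4}$$
The varieties in this last matching are $B^-$-equivariant over $X$.

A perverse sheaf constructible along the $C_y$ is *tilting* if it has one filtration by $!$-extensions and another by $*$-extensions of the sheaves $\mathbb Q_{C_y}[\ell(y)]$. In particular, it is good for $X\to\mathrm{pt}$. There is a unique indecomposable tilting sheaf with support $\overline{C_w}$ [BBM, §1.4]. Its stalk along $C_y$ has dimension $P_{y,w}(1)$. This follows from [BBM, §2.3], BGG reciprocity and the Kazhdan–Lusztig theorem; see also [Y].

**Lemma 3.** *This sheaf underlies a mixed Hodge module $\mathcal T_w$ such that $\mathcal T_w|_{C_y}=E_y\otimes\mathbb Q_{C_y}[\ell(y)]$ for mixed Hodge structures $E_y$, with $E_w=\mathbb Q$.*

*Proof.* We follow the construction of [BBM, Y]. Start with $\mathbb Q_{C_w}[\ell(w)]$ and add the cells of $\overline{C_w}$ in order of decreasing dimension. Suppose $\mathcal M$ has been constructed on an open union of cells $O$, and let $C$ be the next cell. Let $j$ and $i$ be the inclusions of $O$ and $C$ in $O\cup C$.

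The two filtrations of $\mathcal M$ show that $j_!\mathcal M$ and $j_*\mathcal M$ are perverse. So $Q=i^*j_*\mathcal M$ lies in perverse degrees $-1$ and $0$. Its cohomology sheaves are locally constant on the affine space $C$. Hence the adjunction map shows that $Q$ is pulled back from a complex of mixed Hodge structures. Such complexes split, because $\operatorname{Ext}^2$ vanishes for graded-polarizable mixed Hodge structures [Be2]. Thus $Q\cong Q'[1]\oplus Q''$, with $Q'$ and $Q''$ constant mixed Hodge modules.

Let $\mathcal M'$ be the fibre of $j_*\mathcal M\to i_*Q'[1]$. Then $i^!\mathcal M'=Q'$ and $i^*\mathcal M'=Q''$, and the natural map between them is zero. We obtain exact sequences
$$0\to i_*Q'\to\mathcal M'\to j_*\mathcal M\to0,\qquad 0\to j_!\mathcal M\to\mathcal M'\to i_*Q''\to0.$$
So the perverse sheaf underlying $\mathcal M'$ is tilting. It has no summand supported on $C$, since $i^!\mathcal M'\to i^*\mathcal M'$ is zero. Its restriction to $O$ is indecomposable, so it is indecomposable. ∎

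By Lemma 3, $[\mathcal T_w]$ is a $K(\mathrm{pt})$-linear combination of the $\langle Z_y\rangle$. Let $\theta_w\in h_T(X)$ be the class that it matches in this way.

Since $\mathfrak b+\mathfrak b^-=\mathfrak g$, a $B$-equivariant map and a $B^-$-equivariant map from smooth varieties to $X$ are always transverse. By Lemma 1 and (4), the sheaf $\mathcal G=\mathcal T_w\star\mathrm{IC}^v$ is good for $X\to\mathrm{pt}$ and the strata $C_y\cap C^{y'}$, and
$$[\mathcal G]\sim\theta_w\xi^v.\tag{5}$$

**Lemma 4.** $\int_X\theta_w\xi^v=\delta_{v,w}$.

*Proof.* By Lemma 1 and (5), $\mathcal G$ has cohomology only in degree $0$, and the integral equals $\chi_q(H^0(X,\mathcal G))$. The stalk Euler characteristic of $\mathcal G$ is a $T$-invariant constructible function, so $\chi(X,\mathcal G)$ is the sum of its values at the fixed points. Therefore
$$\dim H^0(X,\mathcal G)=\sum_y(-1)^{\ell(y)+\ell(v)}P_{y,w}(1)\,P_{w_0y,w_0v}(1)=\delta_{v,w},$$
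by the inversion formula [KL1, Theorem 3.1]. If $v\neq w$, the group is zero. If $v=w$, then $\mathcal G$ is the trivial Hodge structure at the point $wB$. ∎

### 3.4. End of the proof

Let $U$ be the unipotent radical of $B$, with $T$ acting by conjugation. The exponential map identifies it with an $N$-dimensional $T$-module whose weights are the positive roots. On $U\times X$, consider the smooth equivariant maps
$$\pi(g,x)=g,\qquad \mathrm{pr}(g,x)=x,\qquad\mathrm{act}(g,x)=g^{-1}x.$$

Let $Z\to X$ be any map from a smooth variety, and let $Z'\to X$ be a $B^-$-equivariant one. Then the pullback of $Z$ by $\mathrm{pr}$ and the pullback of $Z'$ by $\mathrm{act}$ are transverse over $U\times X$. Indeed, varying $g$ alone moves $g^{-1}x$ in all directions tangent to its $U$-orbit, and $\mathfrak u+\mathfrak b^-=\mathfrak g$. This applies both to strata and to the varieties in (4) and (5).

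The sheaf $\mathrm{pr}^*\mathcal G[N]$ is good for $\pi$. By Lemma 1,
$$\mathcal K=\pi_*\big(\mathrm{pr}^*\mathcal G[N]\star\mathrm{act}^*\mathrm{IC}^{v'}[N]\big)$$
is a mixed Hodge module on $U$. By (4) and (5),
$$(-1)^N[\mathcal K]\sim\pi_\sharp\big(\mathrm{pr}^*(\theta_w\xi^v)\cdot\mathrm{act}^*\xi^{v'}\big).$$

The right side lies in $h_T(U)=h_T(\mathrm{pt})$, so it can be computed by restricting to $1\in U$. It equals $\int_X\theta_w\xi^v\xi^{v'}$, which is $c^w_{v,v'}$ by Lemma 4. Proposition 2 now gives
$$c^w_{v,v'}\big|_{p=1}\in\mathbb N[q^{\pm1}][[z_1,\dots,z_r]].$$
The coefficient of each monomial in $c^w_{v,v'}$ is a homogeneous polynomial in $p,q$. It therefore lies in $\mathbb N[p,q]$. ∎

## 4. Proof of Theorem B

The idea of computing products with separated descents by the Yang–Baxter equation and fusion is due to Knutson and Zinn-Justin [KZ]. What we add is a form of this construction that is compatible with Kazhdan–Lusztig bases.

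Set $(p,q)=(t,t^{-1})$, so that $u=1$, and put $k=n-m$. Counting inversions gives
$$\ell(\hat e)=\tbinom{m+1}2+\tbinom{k+1}2,\qquad \ell(e|e)=m^2+mk+k^2,$$
and more generally
$$\ell(\hat w)=\ell(\hat e)+\ell(w)+2d(w),\qquad \ell(v|v')=\ell(\hat e)+\tbinom n2+\ell(v)+\ell(v').\tag{6}$$

### 4.1. Word modules

The rearrangements of a given word form a basis of an antispherical Hecke module. The generator $b_h$ acts on positions $h,h+1$ by
$$b(ii)=0,\qquad b(ij)=ji+t\,ij,\qquad b(ji)=ij+t^{-1}ji\qquad(i<j).$$

We use the following facts from [So, §3]. The module has a bar involution, which inverts $t$, commutes with the $b_h$, and fixes the increasing word. For each word $\omega$ there is a unique bar-invariant element $\underline\omega$ congruent to $\omega$ modulo the $t\mathbb Z[t]$-span of the words. It involves only words $\le\omega$ in Bruhat order. Applied to the increasing word, $b_y$ gives $\underline y$ if $y$ is a minimal coset representative, and $0$ otherwise.

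Let $M_0$ be the module generated by $12\cdots n$; it is the regular representation of the Hecke algebra of $S_n$. Let $M$, $M_1$ and $M_2$ be the modules generated respectively by
$$1\cdots m\;o^n\,(m{+}1)\cdots n,\qquad \omega_1=o^m\,(m{+}1)\cdots n,\qquad\omega_2=1\cdots m\;o^k.$$

Define $\iota:M_0\to M$ by substituting for each letter
$$i\mapsto f_i\,oi+g_i\,io,\qquad (f_i,g_i)=\begin{cases}(1,t),&i\le m,\\(t,1),&i>m.\end{cases}$$
Define $\rho:M\to M_1\otimes M_2$ by cutting each word $v|v'$ into its two halves and sending all other words to $0$. The map $\rho$ is linear over the Hecke algebra of $S_n\times S_n$.

For $1\le h<n$, abbreviate $b_-=b_{2h-1}$, $b_0=b_{2h}$ and $b_+=b_{2h+1}$. Note that $b_\pm\,\iota=a\,\iota$.

**Lemma 5.** *We have*
$$\iota\, b_h=(b_-b_+b_0-a)\,\iota,\qquad b_0\,\iota\, b_h=\big((b_-+b_+)b_0-2\big)\,\iota.$$

*Proof.* Both identities are local, so it suffices to apply them to a two-letter word $ij$ with $i\ne j$. Write $b(ij)=ji+t^{\epsilon}ij$, where $\epsilon=\pm1$. We have $f_ig_i=t$, and
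$$b(oi)=t^{-1}f_i\,\iota(i),\qquad b(io)=t^{-1}g_i\,\iota(i).$$
Hence $b_-b_+b_0$ sends the four terms of
$$\iota(ij)=f_if_j\,oioj+f_ig_j\,oijo+g_if_j\,iooj+g_ig_j\,iojo$$
respectively to
$$t^{-1}f_j^2\,\iota(ij),\qquad \iota(ji)+t^{\epsilon-2}f_i^2g_j^2\,\iota(ij),\qquad0,\qquad t^{-1}g_i^2\,\iota(ij).$$
If $i$ and $j$ lie on the same side of $o$, the total coefficient of $\iota(ij)$ is $a+t^\epsilon$. If $i<o<j$, it is $2t+t^{-1}$, and if $j<o<i$, it is $2t^{-1}+t$. These values also equal $a+t^\epsilon$. This proves the first identity.

For the second, work in $S_4$ and put $y=s_2s_1s_3$. Formula (1) gives $b_y=b_2b_1b_3$, and
$$b_jb_y=b_{s_jy}+b_1b_3\quad(j=1,3),\qquad b_3b_{s_1y}=b_{s_3s_1y},\qquad b_2b_{s_3s_1y}=b_{w_0}+b_{s_1y}+b_{s_3y}.$$
Therefore
$$b_{w_0}=\big[b_2(b_1b_3b_2-a)-(b_1+b_3)b_2+2\big]\,b_1b_3.$$
Since $b_{w_0}b_j=a\,b_{w_0}$ for all $j$, the element $b_{w_0}$ annihilates every module of four-letter words with a repeated letter. In particular, it annihilates $\iota(ij)$. Apply the last display to $\iota(ij)$, divide by $a^2$, and use the first identity. ∎

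**Lemma 6.** *We have $\iota(b_w)=\underline{\hat w}$ and $\rho(\underline{v|v'})=b_v\omega_1\otimes b_{v'}\omega_2$. The map $\rho$ kills every other $\underline\omega$.*

*Proof.* The common $a$-eigenspace of $b_1,b_3,\dots,b_{2n-1}$ in $M$ is spanned by concatenations of $n$ factors $ji+t\,ij$ with $i<j$. Since $o$ occurs $n$ times, each factor contains it exactly once. So this eigenspace is $\iota(M_0)$, and by (1) it contains $\underline{\hat e}$.

The word $\hat w$ has coefficient $1$ in the image under $\iota$ of the word $w$, and it occurs in the image of no other word. For $w\ne e$ it does not occur in $\underline{\hat e}$, by (6). Hence $\underline{\hat e}=\iota(e)$. The first identity of Lemma 5 now shows that $\iota$ commutes with the bar involutions. Since $\iota(b_w)$ is congruent to $\hat w$ modulo $t$, it equals $\underline{\hat w}$.

The words $v|v'$ are those whose first half consists of the $n$ largest letters. They form an upper set in Bruhat order, and $e|e$ is the unique one with the fewest inversions. Thus $\ker\rho$ is spanned by the remaining $\underline\omega$ and is bar-stable, and $\rho(\underline{e|e})=\omega_1\otimes\omega_2$. This vector generates $M_1\otimes M_2$, so $\rho$ commutes with the bar involutions. The formula for $\rho(\underline{v|v'})$ follows by uniqueness. ∎

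### 4.2. The intertwiner

Extend scalars to the fraction field of $S$, and put
$$\Phi=\rho\,\Sigma\,\iota:M_0\to M_1\otimes M_2.$$
Fix $h$, and write $z=z_{h,h+1}$ and $\bar z=z_{h+1,h}=-z/(1+az)$. As before, $s_h(\cdot)$ denotes the action on coefficients.

**Lemma 7.** *We have $\Phi(e)=\omega_1\otimes\omega_2$ and*
$$\Phi\circ(1+zb_h)=\big((1+zb_h)\otimes(1+zb_h)\big)\circ s_h(\Phi).$$

*Proof.* Let $\sigma=\prod_i\prod_js_{i+j-1}$, with the factors ordered as in $\Sigma$. It moves the letters in odd positions to the first half and those in even positions to the second half, preserving their order. So it takes the word $\hat e$ to $e|e$.

Each of the $\binom n2$ factors of $\Sigma$ increases the number of inversions by at most one. By (6), only one term of $\Sigma\,\iota(e)$ can survive $\rho$. It starts from $\hat e$ and creates an inversion at every factor. This term is $e|e$ with coefficient $1$, which proves the first claim.

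For the second claim, put $\zeta(y)=(y-1)/(t-t^{-1}y)$. Then
$$\zeta(yy')=-F(-\zeta(y),-\zeta(y')),\qquad\zeta(t^2/y)=1/\zeta(y).$$
So we may write $z_{ij}=\zeta(\eta_i/\eta_j)$, with independent variables $\eta_i$ permuted by $S_n$.

Take labels $l_1,\dots,l_{2n}$ and an expression in the simple reflections of $S_{2n}$. Read the expression from left to right. For each $s_i$, record the factor $1+\zeta(l_i/l_{i+1})b_i$ and then exchange the labels in positions $i$ and $i+1$. By (2) for $S_{2n}$, the resulting product depends only on the permutation, as a rational function of the labels.

Use the labels $(t^2\eta_1,\dots,t^2\eta_n,\eta_1,\dots,\eta_n)$. The product for $\sigma$ is then $\Sigma/\prod_{i<j}z_{ij}$. Consider the relation
$$s_hs_{n+h}\,\sigma=\sigma\,s_{2h}s_{2h-1}s_{2h+1}s_{2h}.$$
Neither side exchanges $t^2\eta_i$ with $\eta_i$, so no pole occurs. The last four factors on the right are
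$$(1+b_0/z)^{-1},\qquad1+zb_-,\qquad1+zb_+,\qquad1+b_0/\bar z.$$
Since $s_h$ multiplies $\prod_{i<j} z_{ij}$ by $\bar z/z$, we obtain
$$(1+zb_h)(1+zb_{n+h})\,s_h(\Sigma)=\Sigma\,(z+b_0)^{-1}(1+zb_-)(1+zb_+)(\bar z+b_0).\tag{7}$$

On the other hand, $b_\pm\iota=a\iota$ and Lemma 5 give
$$\begin{aligned}(1+zb_-)(1+zb_+)(\bar z+b_0)\,\iota&=\big[b_0+z\big((b_-+b_+)b_0-1\big)+z^2(b_-b_+b_0-a)\big]\iota\\&=(z+b_0)\,\iota\,(1+zb_h).\end{aligned}$$
Compose (7) with $\iota$ on the right and $\rho$ on the left. ∎

### 4.3. End of the proof

By Lemma 7, the recursion (2), and induction on $\ell(y)$,
$$\Phi(R(y))=R(y)\omega_1\otimes R(y)\omega_2\qquad\text{for all }y\in S_n.$$
Let $\phi^w_{v,v'}$ be the coefficient of $b_v\omega_1\otimes b_{v'}\omega_2$ in $\Phi(b_w)$. Comparing coefficients gives
$$\sum_w\phi^w_{v,v'}\,\xi^w(y)=\xi^v(y)\,\xi^{v'}(y)\qquad\text{for all }y.$$
Hence $\phi^w_{v,v'}=c^w_{v,v'}$. By Lemma 6, this is the coefficient of $\underline{v|v'}$ in $\Sigma\,\underline{\hat w}$, which equals the coefficient of $b_{v|v'}$ in $\Sigma\, b_{\hat w}$. This proves the rule at $u=1$.

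For general $p,q$, that coefficient is homogeneous of degree $\ell(v)+\ell(v')-\ell(w)-2d(w)$, by (6). So is $u^{d(w)}c^w_{v,v'}$, and the two are therefore equal.

Finally, (1) gives
$$u^{d(w)}c^w_{v,v'}=\sum_In_I\prod_{(i,j)\in I}z_{ij},\qquad n_I\in\mathbb N[a,u],$$
where $I$ runs over sets of pairs $i<j$. Each $z_{ij}$ lies in $\mathbb N[a,u][[z_1,\dots,z_{n-1}]]$ and is nonzero modulo $u$. No cancellation is possible, and the left side is divisible by $u^{d(w)}$. So every $n_I$ is divisible by $u^{d(w)}$. ∎
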